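\documentclass[a4paper,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{question}[lemma]{Open Question}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\x}{\mathbf x}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{flushleft}
{\Large\bf Luck's criterion for layered Ising models\\[1mm] without smallness conditions}\\[5mm]
{\small\textbf{Abstract.}
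The free energy of a planar Ising model whose vertical couplings depend only on the row is an integral of Lyapunov exponents of canonical systems. We bound the temperature derivatives of these exponents by the length of intervals on which the determinant of the integrated Hamiltonian reaches a threshold. This leads to a proof of the classification of aperiodic layerings predicted by Tracy and Luck, for modulations of any strength. For every bounded stationary ergodic layering we find the amplitude of Onsager's logarithm and decide when it is nonzero. For primitive substitutions the specific heat diverges logarithmically, is H\"older continuous, or is infinitely differentiable, according as the fluctuations of the couplings are bounded, logarithmic, or larger. In the logarithmic case on two letters we determine the specific heat exponent, for all couplings outside a discrete set, and show that it varies continuously.}
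\end{flushleft}

\section{Introduction}

We consider the Ising model on the square lattice with energy
\[
-\sum_{i,j}\big(J\sigma_{i,j}\sigma_{i+1,j}+E_j\,\sigma_{i,j-1}\sigma_{i,j}\big),\qquad \sigma_{i,j}=\pm1 .
\]
Here $J>0$ is fixed, and $(E_j)_{j\in\Z}$ is a stationary ergodic sequence with values in a compact subset of $(0,\infty)$. Periodic, quasi-periodic and substitution sequences, with their natural invariant measures, are all of this kind. The free energy $F(\beta)$ is the logarithm of the partition function per site in infinite volume, and the specific heat is $\beta^2F''(\beta)$.

The critical point $\beta_c$ is the unique zero of the increasing function $\beta\mapsto\E[4\beta J+2\log\tanh\beta E_0]$. The local deviations from criticality and their \emph{fluctuation} are
\begin{equation}\label{wD}
w_j:=4\beta_cJ+2\log\tanh\beta_cE_j,\qquad D(n):=\max_{m\le n}\|w_1+\dots+w_m\|_{L^\infty}.
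\end{equation}
For constant couplings, Onsager \cite{On} found that the specific heat diverges like $\log(1/|\beta-\beta_c|)$. Au-Yang and McCoy \cite{AM} obtained the same behaviour for periodic layerings. McCoy and Wu \cite{MW1} argued that independent couplings destroy the divergence; see \cite{CGG} for a mathematical analysis of their continuum approximation.

Our subject is the aperiodic order that lies between these extremes. Tracy obtained the logarithm for the Fibonacci sequence \cite{T1}, and suggested that for a substitution sequence its survival is decided by the Pisot property \cite{T2}. Luck \cite{Lu} then predicted the following classification, a form of what is now called the Harris--Luck criterion.
\begin{itemize}
\item[$\rhd$] If the fluctuation is bounded, the logarithm survives, with an amplitude proportional to the velocity of the fermionic excitations.
\item[$\rhd$] If it grows logarithmically, the specific heat exponent $\alpha$ is negative and varies continuously with the strength of the modulation.
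\item[$\rhd$] If it grows like a power, $F$ has derivatives of all orders at $\beta_c$.
\end{itemize}
These predictions are supported by renormalisation calculations for the associated quantum chain \cite{ITKS,HGB}. They give an exponent $z$ for the scaling of the critical spectrum, from which $\alpha=1-z$ is inferred by scaling arguments. On the rigorous side, Gallone and Mastropietro \cite{GM} proved Onsager behaviour for weak analytic quasi-periodic modulations with Diophantine frequencies; their modulations need not be layered. We know of no earlier proof of the classification for substitution sequences, and of no necessary and sufficient condition for the logarithm.

We obtain both from a device in the spectral theory of canonical systems. Langer, Reiffenstein and Woracek \cite{LRW} measure the growth of a monodromy matrix at the point $ir$ by counting disjoint intervals on which the integrated Hamiltonian $\Omega$ satisfies $\det\Omega\ge1/r^2$. Reiffenstein \cite{Re} combined this count with Minkowski's determinant inequality to remove regularity conditions from estimates of Nevanlinna matrices. Each Fourier mode of the layered Ising model is a canonical system at an imaginary spectral parameter (for a related connection see \cite{CHM}). In Section~\ref{S3} we show that the length of the same intervals controls the analyticity of a mode in the \emph{temperature}. The applications are as follows.
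\begin{itemize}
\item[$\rhd$] Theorem~\ref{amp} gives the amplitude of the logarithm for every admissible sequence. It is nonzero exactly when $w_j=g_j-g_{j-1}$ with a stationary sequence $g_j$ such that $\E e^{|g_0|}<\infty$.
\item[$\rhd$] Theorem~\ref{tri} establishes the three regimes for every primitive substitution, on any alphabet and at any strength. On two letters this proves Tracy's criterion (Corollary~\ref{two}).
\item[$\rhd$] Theorem~\ref{sharp} shows that $\alpha=1-z$ for marginal substitutions on two letters, except possibly for a discrete set of couplings.
\end{itemize}
For marginal substitutions on larger alphabets we prove only $\alpha\le1-z$. Luck also predicted an exponentially small singular part in the third regime; we prove smoothness there, but not the presence of a singularity.

\section{Preliminaries}

We write $\delta:=\beta-\beta_c$ and restrict $\beta$ to a small fixed interval around $\beta_c$. The letters $c,C$ denote positive constants which do not depend on $\beta$, $\theta$ or on indices, and $f\asymp g$ means $cg\le f\le Cg$. For non-integer $s$, $C^s$ is the usual H\"older class. We define the specific heat exponent by
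\[
2-\alpha:=\sup\{s: F\in C^s\text{ in a neighbourhood of }\beta_c\}.
\]

\subsection{Transfer matrices}

For $\theta\in(0,\pi)$ put
\[
p_\pm:=\cosh2\beta J\pm\cos\theta\sinh2\beta J,\qquad q:=\sin\theta\sinh2\beta J,
\]
so that $p_+p_-=1+q^2$. Let $T:=\left(\begin{smallmatrix}p_-&q\\q&p_+\end{smallmatrix}\right)$ and $V_j:=\diag(1,\tanh^2\beta E_j)$. On a cylinder of even circumference $L$, with rows $0,\dots,n$ and free ends, the free fermion solution \cite{SML,MW1} gives the partition function
\[
2^{L(n+1)}\prod_{j=1}^n\cosh^L(\beta E_j)\prod_{l=1}^{L/2}\big(TV_nT\cdots V_1T\big)_{11}\Big|_{\theta=(2l-1)\pi/L}.
\]
We introduce
\[
\eps:=\frac q{\sqrt{1+q^2}},\qquad \omega_j:=\log\frac{p_+}{p_-}+2\log\tanh\beta E_j,\qquad
M_j:=\begin{pmatrix}1&\eps e^{\omega_j}\\ \eps&e^{\omega_j}\end{pmatrix},
\]
and $W(m,n):=M_n\cdots M_{m+1}$. Since $T=p_-Q\left(\begin{smallmatrix}1&\eps\\ \eps&1\end{smallmatrix}\right)Q$ with $Q=\diag(1,\sqrt{p_+/p_-})$, the matrix entry above equals $p_-^{n+1}W(-1,n)_{11}$. The limit
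\[
\gamma(\beta,\theta):=\lim_{n\to\infty}\frac1n\,\E\log W(0,n)_{11}
\]
exists by superadditivity. It is the top Lyapunov exponent of $(M_j)$, because all entries of $W(0,n)$ are comparable for fixed $\theta$. Letting $L\to\infty$ and then $n\to\infty$, bounded convergence gives
\begin{equation}\label{F}
F(\beta)=\log2+\log\cosh\beta J+\E\log\cosh\beta E_0+\frac1{2\pi}\int_0^\pi\gamma(\beta,\theta)\dd\theta .
\end{equation}
The first three terms are analytic.

The following facts are immediate from the definitions. We have $\eps\asymp\sin\theta$. The functions $\log\eps$ and $\omega_j$ are holomorphic in $\beta$ on a fixed disc around $\beta_c$, with derivatives bounded uniformly in $\theta$ and $j$. Finally, $\omega_j(\beta_c,0)=w_j$, $\partial_\beta\omega_j(\beta,0)\asymp1$ and $\omega_j(\beta,\theta)=\omega_j(\beta,0)+O(\theta^2)$. Hence $h_j:=\omega_j-w_j$ satisfies
\begin{equation}\label{h}
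|h_j|\le C(|\delta|+\theta^2),\qquad\text{and}\quad h_j\operatorname{sgn}\delta\ge c|\delta|\ \text{ if }\theta\le|\delta|.
\end{equation}

\subsection{The canonical system of a mode}

Define $S_j$ by $S_0=0$ and $S_j-S_{j-1}=\omega_j$. Then
\begin{equation}\label{gauge}
M_j=\diag(1,e^{S_j})\begin{pmatrix}1&\eps e^{S_j}\\ \eps e^{-S_j}&1\end{pmatrix}\diag(1,e^{-S_{j-1}}).
\end{equation}
Up to a scalar and a constant change of basis, the middle factor is the transfer matrix over $[j-1,j)$ of the canonical system with Hamiltonian $H=\diag(e^{S_j},e^{-S_j})$, at the spectral parameter $i\operatorname{artanh}\eps$. For $\Omega(m,n):=\int_m^nH$ we have
\[
\det\Omega(m,n)=\sum_{j,k=m+1}^ne^{S_j-S_k}=\sum_{j,k=m+1}^n\cosh(S_j-S_k).
\]
This depends only on the couplings between $m$ and $n$. Minkowski's determinant inequality shows that $\sqrt{\det\Omega}$ is superadditive over adjacent intervals; in particular $\det\Omega(m,n)\ge(n-m)^2$. We write $\Omega_c$ for $\Omega$ at $(\beta,\theta)=(\beta_c,0)$. By \eqref{h},
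\begin{equation}\label{comp}
\det\Omega(0,n)\ge e^{-Cn(|\delta|+\theta^2)}\det\Omega_c(0,n).
\end{equation}
Keeping only the first-order terms in the product of the middle factors of \eqref{gauge}, we see that $W=W(m,n)$ satisfies
\begin{equation}\label{entries}
W_{12}\ge\eps e^{-S_m}\!\sum_{j=m+1}^ne^{S_j},\qquad W_{21}\ge\eps e^{S_n}\!\sum_{j=m+1}^ne^{-S_j}.
\end{equation}
Moreover $W_{11}\ge1$, $W_{22}\ge e^{S_n-S_m}$ and $0<\det W\le e^{S_n-S_m}$.

The next lemma expresses Birkhoff's contraction principle \cite{Bi} through $\det\Omega$.

\begin{lemma}\label{contr}
Let $W$ be $W(m,n)$ or its transpose, and put
\[
f(x):=\log\frac{W_{21}+W_{22}e^x}{W_{11}+W_{12}e^x}.
\]
Then $f$ maps the strip $|\im x|\le1$ into itself, and on this strip
\[
|f'(x)|\le\min\Big\{1,\frac1{3\eps^2\det\Omega(m,n)}\Big\}.
\]
\end{lemma}

\begin{proof}
We have $f'(x)=e^x\det W/[(W_{11}+W_{12}e^x)(W_{21}+W_{22}e^x)]$. As $\operatorname{Re}e^x>0$, the denominator has modulus at least $W_{11}W_{22}|e^x|$. Thus $|f'|\le1$, and the strip is invariant because $f$ is real on $\R$. As $|\arg e^x|\le\pi/3$, the modulus of the denominator is also at least
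\[
\tfrac34(W_{11}+W_{12}|e^x|)(W_{21}+W_{22}|e^x|)\ge3W_{12}W_{21}|e^x|.
\]
By \eqref{entries}, $W_{12}W_{21}\ge\eps^2\det\Omega(m,n)\det W$.
\end{proof}

\section{Universal bounds for the derivatives}\label{S3}

The quantity that governs all our estimates is
\[
\xi=\xi(\beta,\theta):=\min\big\{n:\ \det\Omega(0,n)\ge1/\eps^2\text{ almost surely}\big\}.
\]

\begin{theorem}\label{key}
The function $\gamma(\cdot,\theta)$ extends holomorphically to the disc with centre $\beta$ and radius $c/\xi(\beta,\theta)$, and
\begin{equation}\label{deriv}
|\partial_\beta^k\gamma(\beta,\theta)|\le C^kk!\,\xi(\beta,\theta)^{k-1},\qquad k\ge1.
\end{equation}
The second derivative also satisfies
\begin{equation}\label{aver}
|\partial_\beta^2\gamma(\beta,\theta)|\le C+C\sum_{n=1}^\infty\E\min\Big\{1,\frac1{\eps^2\det\Omega(0,n)}\Big\}.
\end{equation}
\end{theorem}

Before proving this, we note that only small values of $\theta$ can cause a singularity.

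\begin{corollary}\label{large}
We have $\xi\le C/\theta$ for $\theta\le\pi/2$. The free energy is of class $C^1$, and $\int_{\theta_0}^\pi\gamma\dd\theta$ is of class $C^\infty$ for every $\theta_0>0$.
\end{corollary}

\begin{proof}
The first claim follows from $\det\Omega(0,n)\ge n^2$. For $\theta\ge\pi/2$ we have $\omega_j\le-c$, hence $\det\Omega(0,n)\ge e^{c(n-1)}$ and $\xi\le C(1+|\log\sin\theta|)$. So \eqref{deriv} justifies differentiating under the integral sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Let $\tilde\beta$ be complex with $|\tilde\beta-\beta|\le c/\xi$, and mark quantities evaluated at $\tilde\beta$ by a tilde. For small $c$, the numbers $\log\eps$ and $\omega_j$ change by at most $\eta:=1/(100\xi)$. We claim that $\tilde W(0,n)_{11}\ne0$.

Let $\varphi(x):=\log(1+e^x)$, and note that $|\varphi'|\le1$ for $|\im x|\le\pi/2$. The matrix $M_j$ acts on the direction $(1,e^x)^\top$ by
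\[
f_j(x)=\log\eps+\varphi(x+\omega_j-\log\eps)-\varphi(x+\omega_j+\log\eps).
\]
Therefore $|\tilde f_j(x)-f_j(x)|\le5\eta$ for $|\im x|\le1$. Set $x_1:=\log\eps$ and $x_j:=f_j(x_{j-1})$, and define $\tilde x_j$ likewise.

Suppose that $|\tilde x_m-x_m|\le1/10$, which holds for $m=1$. Each $f_j$ is $1$-Lipschitz on the strip. By induction on $j\in\{m+1,\dots,m+\xi\}$ we get
\[
|\tilde x_j-f_j\circ\dots\circ f_{m+1}(\tilde x_m)|\le5\eta(j-m)\le\tfrac1{20},\qquad |\tilde x_j-x_j|\le\tfrac3{20}.
\]
For $j=m+\xi$ the composition contracts by the factor $1/3$, by Lemma~\ref{contr} and the definition of $\xi$. Thus $|\tilde x_{m+\xi}-x_{m+\xi}|\le\frac1{30}+\frac1{20}<\frac1{10}$, and we can proceed to the next interval. Consequently $|\im\tilde x_j|\le3/20$ for all $j$, and
\[
\tilde W(0,n)_{11}=\prod_{j=2}^n\big(1+\tilde\eps\,e^{\tilde x_{j-1}+\tilde\omega_j}\big)\ne0.
\]

Next we use the expansion
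\begin{equation}\label{paths}
W(0,n)_{11}=\sum_{\nu}\prod_{j=1}^n(M_j)_{\nu_j\nu_{j-1}},\qquad \nu_j\in\{1,2\},\quad\nu_0=\nu_n=1.
\end{equation}
Its terms are positive, so $|\tilde W(0,n)_{11}|\le e^{2n\eta}W(0,n)_{11}$. The holomorphic function $\frac1n\log(\tilde W(0,n)_{11}/W(0,n)_{11})$ of $\tilde\beta$ thus vanishes at $\beta$ and has real part at most $2\eta$. By Carath\'eodory's inequality its $k$-th Taylor coefficient is bounded by $4\eta(\xi/c)^k$. Take expectations and let $n\to\infty$. Vitali's theorem gives the holomorphic extension, the convergence of all derivatives, and \eqref{deriv}.

For \eqref{aver}, fix the couplings and normalise the terms of \eqref{paths} to a probability measure, under which $(\nu_j)$ is a Markov chain. With $X_j:=\partial_\beta\log(M_j)_{\nu_j\nu_{j-1}}$, the second derivative of $\log W(0,n)_{11}$ is the variance of $\sum X_j$ plus the mean of $\sum\partial_\beta X_j$. Both $X_j$ and $\partial_\beta X_j$ are bounded. For $0<j<k<n$, the Markov property bounds $|\operatorname{Cov}(X_j,X_{k+1})|$ by a constant times
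\[
P(\nu_k=2\mid\nu_j=2)-P(\nu_k=2\mid\nu_j=1)=\frac{y\det W}{(W_{12}+yW_{22})(W_{11}+yW_{21})},
\]
where $W=W(j,k)$ and $y=W(k,n)_{12}/W(k,n)_{11}$. This is $f'(\log y)$ for the transpose of $W$. Apply Lemma~\ref{contr}, sum over $j,k$, take expectations and divide by $n$.
\end{proof}

\section{The amplitude of the logarithm}

Since $\sqrt{\det\Omega_c}$ is stationary and superadditive, Kingman's theorem shows that
\[
v:=\lim_{n\to\infty}\frac n{\sqrt{\det\Omega_c(0,n)}}\in[0,1]
\]
exists and is constant almost surely. It plays the role of Luck's velocity. Put
\[
\varkappa:=\sinh2\beta_cJ,\qquad \mu:=4J+4\,\E\frac{E_0}{\sinh2\beta_cE_0},\qquad A:=\frac{\mu^2v}{8\pi\varkappa}.
\]
Note that $\mu=\E\,\partial_\beta\omega_0(\beta_c,0)$.

\begin{theorem}\label{amp}
For every stationary ergodic sequence $(E_j)$ with values in a compact subset of $(0,\infty)$ the following statements hold.
\begin{enumerate}
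\item[\rm(i)] As $\beta\to\beta_c$,
\[
\frac{F'(\beta)-F'(\beta_c)}{\beta-\beta_c}=\big(A+o(1)\big)\log\frac1{|\beta-\beta_c|}.
\]
\item[\rm(ii)] We have $A>0$ if and only if $w_j=g_j-g_{j-1}$ for a stationary sequence $(g_j)$ on the underlying ergodic system with $\E e^{|g_0|}<\infty$. In that case $v=(\E e^{g_0}\,\E e^{-g_0})^{-1/2}$.
\item[\rm(iii)] If $D(n)$ is bounded, then $A>0$, the function $F$ is $C^2$ in a punctured neighbourhood of $\beta_c$, and $F''(\beta)\sim A\log(1/|\beta-\beta_c|)$.
\end{enumerate}
\end{theorem}

For $E_j\equiv J$ we have $v=\varkappa=1$ and $\mu=8J$, which gives Onsager's value $A=8J^2/\pi$. Here is an aperiodic illustration.

\begin{example}
Let $\phi$ be irrational and $\ell\in(0,1)$. For $x$ uniform on the circle, let $E_j=E_a$ if the fractional part $\{x+j\phi\}$ lies in $[0,\ell)$, and $E_j=E_b\neq E_a$ otherwise. With
\begin{equation}\label{rho}
\varrho:=\tanh(\beta_cE_a)/\tanh(\beta_cE_b)
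\end{equation}
we have $w_j=2\log\varrho\cdot(\{x+j\phi-\ell\}-\{x+j\phi\})$.

If $\ell\in\Z\phi+\Z$, the sums of the $w_j$ telescope and (iii) applies. In the Sturmian case $\ell=\{\phi\}$, the variable $g_0$ is uniform on an interval of length $2|\log\varrho|$, so $v=2\log\varrho/(\varrho-\varrho^{-1})$. Conversely, if $w_j=g_j-g_{j-1}$, then $\exp(\pi ig_0/\log\varrho)$ is an eigenfunction of the rotation with eigenvalue $e^{-2\pi i\ell}$. Thus the logarithm survives exactly when $\ell\in\Z\phi+\Z$. No Diophantine condition is involved.
\end{example}

We begin with part (ii). The argument is a version of the classical fact that tight cocycles are coboundaries, cf.\ \cite{MS}.

\begin{proof}[Proof of Theorem~\ref{amp}\,{\rm(ii)}]
If $w_j=g_j-g_{j-1}$, the ergodic theorem gives
\[
n^{-2}\det\Omega_c(0,n)\to\E e^{g_0}\,\E e^{-g_0}\in[1,\infty].
\]
It remains to construct $g$ when $v>0$. Let $(\mathcal X,\mathsf T)$ be the underlying invertible ergodic system, and let $S_j$ be the sums of the $w_j$. Consider the unitary operator $(Uf)(x,y):=f(\mathsf Tx,y+w_1(x))$ on $L^2(\mathcal X\times\R)$. For $f(x,y)=e^{-y^2}$,
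\[
\Big\|\frac1n\sum_{j=1}^nU^jf\Big\|^2=\frac{\sqrt{\pi/2}}{n^2}\,\E\sum_{j,k=1}^ne^{-(S_j-S_k)^2/2}.
\]
With probability tending to one, $\sum\cosh(S_j-S_k)\le2n^2/v^2$. Then at least half of the pairs satisfy $\cosh(S_j-S_k)\le4/v^2$, so the displayed norms stay away from zero. The mean ergodic theorem provides an invariant function $\bar f\ne0$. By ergodicity, $\int|\bar f(x,y)|^2\dd y$ is a positive constant. The smallest median $g(x)$ of the measure $|\bar f(x,y)|^2\dd y$ satisfies $g(\mathsf Tx)=g(x)+w_1(x)$. Put $g_j:=g\circ\mathsf T^j$.
\end{proof}

The other two parts rest on the following lemma.

\begin{lemma}\label{mode}
If $\theta\to0$ and $\delta/\theta\to0$, then $\theta\,\partial_\beta^2\gamma(\beta,\theta)\to2\pi A$.
\end{lemma}

\begin{proof}
Suppose first that $v=0$ and $|\delta|\le\theta$. Multiply the sum in \eqref{aver} by $\theta$ and write it as an integral over $t>0$, with $n=\lceil t/\theta\rceil$. The integrand is at most $\min\{1,Ct^{-2}\}$. For fixed $t$ it tends to zero by \eqref{comp}, since $n^{-2}\det\Omega_c(0,n)\to\infty$. The claim follows by dominated convergence.

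Now let $v>0$, fix $t\in\R$, and take $\delta=t\theta$. With $g$ as in (ii),
\[
\hat M_j:=\diag(1,e^{-g_j})M_j\diag(1,e^{g_{j-1}})=I+\theta X_j+O\big(\theta^2e^{|g_j|}\big),
\]
where
\[
X_j:=\begin{pmatrix}0&\varkappa e^{g_j}\\ \varkappa e^{-g_j}&t\,\partial_\beta\omega_j(\beta_c,0)\end{pmatrix}
\]
is stationary and integrable. Put $\hat W:=\hat M_n\cdots\hat M_1$ with $n=\lfloor R/\theta\rfloor$ and $R>0$ fixed. Split this product into $l$ consecutive parts of almost equal length. By the ergodic theorem each part is $I+(R/l)\E X_0+O(l^{-2})+o(1)$ as $\theta\to0$. Since $l$ is arbitrary, $\hat W\to\exp(R\,\E X_0)$ almost surely.

The conjugation does not change the upper left entry of a product, so super- and subadditivity give
\[
\E\log\hat W_{11}\le n\gamma\le\E\log\|\hat W\|.
\]
Both logarithms lie between $0$ and $C\theta\sum_{j\le n}e^{|g_j|}$, and these bounds are uniformly integrable. Let $\theta\to0$ and then $R\to\infty$. By the Perron--Frobenius theorem, $\gamma/\theta$ converges to the top eigenvalue of $\E X_0$:
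\[
\frac{\gamma(\beta_c+t\theta,\theta)}\theta\to\frac{\mu t}2+\sqrt{\frac{\mu^2t^2}4+\frac{\varkappa^2}{v^2}}.
\]
By Theorem~\ref{key} and $\xi\le C/\theta$, the left side is holomorphic and uniformly bounded on a fixed disc around $t=0$. Hence its second derivative converges uniformly near $0$. The second derivative of the right side at $0$ is $\mu^2v/(4\varkappa)=2\pi A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{amp}\,{\rm(i)} and {\rm(iii)}]
Fix a large $R$ and split the integral in \eqref{F} at $R|\delta|$ and $1/R$. Since $|\partial_\beta\gamma|\le C$, the first part contributes $O(R|\delta|)$ to $F'(\beta)-F'(\beta_c)$. The last part is smooth by Corollary~\ref{large}. In the middle part, Lemma~\ref{mode} shows that $\theta\,\partial^2_\beta\gamma$ is as close to $2\pi A$ as we wish on the whole segment from $\beta_c$ to $\beta$, if $R$ is large. This proves (i).

If $D$ is bounded, then $\det\Omega_c(0,n)\le Cn^2$ and so $v>0$. Let $\theta\le|\delta|$ and $n\ge4/|\delta|$. In the sum defining $\det\Omega(0,n)$, pair the first $\lceil1/|\delta|\rceil$ indices with the last $\lceil1/|\delta|\rceil$. By \eqref{h} we get $\det\Omega(0,n)\ge c\,\delta^{-2}e^{c|\delta|n}$. Hence
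\[
\xi\le\frac C{|\delta|}\Big(1+\log\frac{|\delta|}\theta\Big),\qquad\theta\le|\delta|.
\]
By \eqref{deriv} we may differentiate \eqref{F} twice for $\delta\ne0$, and $\int_0^{|\delta|}|\partial_\beta^2\gamma|\dd\theta\le C$. The range $|\delta|\le\theta\le R|\delta|$ contributes at most $C\log R$. The remaining ranges are treated as before.
\end{proof}

\section{Substitution sequences and situations where the bound is attained}

Let $\varsigma$ be a primitive substitution on a finite alphabet with at least two letters. A word is \emph{legal} if it occurs in an iterated image of a letter. The two-sided sequences $(x_j)$ all of whose factors are legal form a minimal, uniquely ergodic subshift, which does not change when $\varsigma$ is replaced by a power \cite{Qu}. We assign a coupling $E_x>0$ to each letter $x$ and put $E_j:=E_{x_j}$.

For a word $\x$ we write $w(\x)$ for the sum of the numbers \eqref{wD} along $\x$, and $\det\Omega_c(\x)$ for the corresponding determinant. If $\tau$ is any substitution and $u$ is a function on its alphabet, we define a matrix by
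\[
N_\tau(u)_{rr'}:=\sum_{i:\,r_i=r'}e^{u(r_1)+\dots+u(r_{i-1})},\qquad\text{where }\tau(r)=r_1\cdots r_l.
\]
Thus $N_\tau(0)$ is the incidence matrix of $\tau$.

\subsection{The three regimes}

\begin{theorem}\label{tri}
For a primitive substitution and arbitrary positive couplings, the limit
\[
z:=\lim_{|\x|\to\infty}\frac{\log\det\Omega_c(\x)}{2\log|\x|}\in[1,\infty]
\]
over legal words exists, and exactly one of the following cases occurs.
\begin{enumerate}
\item[\rm(I)] $D(n)$ is bounded. Then $z=1$, and $F''(\beta)\sim A\log(1/|\beta-\beta_c|)$ with $A>0$.
\item[\rm(II)] $D(n)\asymp\log n$ for large $n$. Then $1<z<\infty$, and $F\in C^s$ near $\beta_c$ for every $s<1+z$. In particular the specific heat is H\"older continuous.
\item[\rm(III)] $D(n)/\log n\to\infty$. Then $z=\infty$, and $F\in C^\infty$ near $\beta_c$.
\end{enumerate}
\end{theorem}

On two letters the case can be read off from the second eigenvalue $\lambda_2$ of the incidence matrix.

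\begin{corollary}\label{two}
Let $\varsigma$ be a primitive substitution on $\{a,b\}$ whose subshift is not periodic, and let $E_a\ne E_b$. Then {\rm(I)}, {\rm(II)} and {\rm(III)} hold for $|\lambda_2|<1$, $|\lambda_2|=1$ and $|\lambda_2|>1$, respectively. In particular the specific heat is unbounded near $\beta_c$ if and only if $|\lambda_2|<1$.
\end{corollary}

The growth of $D(n)$ for substitutions was studied by Adamczewski \cite{Ad}. We need lower bounds for $\det\Omega_c$ on \emph{all} legal words, and derive them with Durand's return words \cite{Du}.

After passing to a power, there is a letter $a$ such that $\varsigma(a)$ begins with $a$. Cut the fixed point $\lim\varsigma^k(a)$ in front of every $a$. The pieces form a finite set $\mathcal R$ of \emph{return words}. For $r\in\mathcal R$ the word $\varsigma(r)$ is a concatenation of return words, and this defines a substitution $\tau$ on $\mathcal R$. Passing to a further power, we may assume that $\varsigma(a)$ contains $ra$ for all $r\in\mathcal R$. Then all words $\tau(r)$ begin with the same $r_0$, and each contains every return word in a non-final position.

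Let $\lambda>1$ be the Perron eigenvalue of the positive matrix $N:=N_\tau(0)$. We call the words $\varsigma^k(r)$, $r\in\mathcal R$, the \emph{tiles of level $k$}. Their lengths are $\asymp\lambda^k$, and they cut the fixed point into nested partitions. The vectors
\[
u_k(r):=w(\varsigma^k(r)),\qquad r\in\mathcal R,
\]
satisfy $u_k=N^ku_0$. We measure them in the maximum norm. The size of $u_k$ is comparable to the norm of $N^k$ on the cyclic subspace generated by $u_0$. So the Jordan form leaves three possibilities: $\|u_k\|$ decays at least exponentially, or $\|u_k\|\asymp1$, or $\|u_k\|\to\infty$.

\begin{lemma}\label{growth}
In these three cases, respectively, the assertions about $D$ and $z$ in {\rm(I)}, {\rm(II)} and {\rm(III)} hold. Moreover, there is always a $\varpi<1$ with $D(n)\le Cn^\varpi$.
\end{lemma}

\begin{proof}
A legal word of length $n$ consists of boundedly many letters together with boundedly many tiles of each level $k\le\log_\lambda n+C$. Hence
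\begin{equation}\label{Dup}
D(n)\le C+C\sum_{k\le\log_\lambda n+C}\|u_k\|.
\end{equation}
Unique ergodicity and $\E w_0=0$ give $u_k=o(\lambda^k)$. The other eigenvalues of $N$ have modulus less than $\lambda$, which yields the bound $Cn^\varpi$. In the opposite direction,
\begin{equation}\label{Dlow}
|\x|^2\le\det\Omega_c(\x)\le|\x|^2e^{D(|\x|)}.
\end{equation}
These inequalities settle the first case.

Put $R_k(r):=\sqrt{\det\Omega_c(\varsigma^k(r))}$. Minkowski's inequality gives $R_{k+1}\ge NR_k$, and we now quantify its strictness. Choose $r$ with $|u_{k+1}(r)|=\|u_{k+1}\|$. Every tile of level $k+2$ contains $\varsigma^{k+1}(r)$ followed by another tile of level $k+1$. Both begin with $\varsigma^k(r_0)$. These two copies contribute to $\Omega_c$ matrices of the form $\diag(y_1,y_2)$ and $\diag(e^ty_1,e^{-t}y_2)$, where $t=u_{k+1}(r)$. The square root of the determinant of their sum is $2\cosh(t/2)R_k(r_0)$. Applying Minkowski's inequality to this sum and the remaining tiles of level $k$, we obtain componentwise
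\[
R_{k+2}\ge N^2R_k+2\big(\cosh(\|u_{k+1}\|/2)-1\big)R_k(r_0).
\]
Let $\pi$ be the left Perron probability vector of $N$. The sequence $a_k:=\lambda^{-k}\pi\cdot R_k$ is nondecreasing, and $R_k(r_0)\ge\max R_{k-1}\ge\lambda^{k-1}a_{k-1}$. Therefore
\begin{equation}\label{gain}
a_{k+2}\ge a_{k-1}\Big(1+2\lambda^{-3}\big(\cosh(\|u_{k+1}\|/2)-1\big)\Big).
\end{equation}
A legal word of length $n$ contains all tiles of some level $\log_\lambda n-O(1)$. It is also a factor of a tile of level $\log_\lambda n+O(1)$, since it lies in two adjacent tiles and there are only finitely many adjacent pairs of return words. If $\|u_k\|\to\infty$, then $a_k$ grows faster than any exponential. Thus $z=\infty$, and \eqref{Dlow} settles the third case.

Let finally $\|u_k\|\asymp1$. By \eqref{gain}, $a_k$ grows at least exponentially. In view of \eqref{Dup} and \eqref{Dlow}, it remains to show that $k^{-1}\log R_k(r)$ has a finite limit independent of $r$. We have $R_k^2=Y_k^+Y_k^-$, where $Y_k^\pm(r)$ is the sum of $e^{\pm w(\x)}$ over the nonempty prefixes $\x$ of $\varsigma^k(r)$. These vectors obey
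\begin{equation}\label{Y}
Y_{k+1}^\pm=N_\tau(\pm u_k)Y_k^\pm .
\end{equation}
Up to an exponentially small error, $u_k$ equals $N^k\bar u$, where $\bar u$ is a sum of eigenvectors with unimodular eigenvalues. Dropping the error changes $Y_k^\pm$ by a bounded factor. For $u$ in the orbit closure of $\bar u$, let $\Pi_k(u)$ be the logarithm of the norm of $N_\tau(\pm N^{k-1}u)\cdots N_\tau(\pm u)$. The entries of the factors lie in a compact subset of $(0,\infty)$. Hence $\log Y_k^\pm(r)=\Pi_k(\bar u)+O(1)$ and
\[
|\Pi_{k+l}(u)-\Pi_k(u)-\Pi_l(N^ku)|\le C.
\]
So $\Pi_{kl}(\bar u)/(kl)$ is within $C/l$ of the average of $\Pi_l(N^{il}\bar u)/l$ over $0\le i<k$. This average converges as $k\to\infty$, its terms being almost periodic in $i$. As $l$ is arbitrary, $\Pi_k(\bar u)/k$ converges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tri}]
By Lemma~\ref{growth} and Theorem~\ref{amp}\,(iii), only the regularity of $F$ in cases (II) and (III) is left. We claim that for every $z'\in(1,z)$, uniformly in $\beta$,
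\begin{equation}\label{xiz}
\xi(\beta,\theta)\le C_{z'}\,\theta^{-1/z'},\qquad0<\theta\le1/2.
\end{equation}
Fix a finite $y\in(z',z)$, so that $\det\Omega_c(0,n)\ge cn^{2y}$ for all $n$.

If $|\delta|\le\theta^{1/y}$, put $n:=\lceil\theta^{-1/y}\rceil$. By \eqref{comp}, $\sqrt{\det\Omega(0,n)}\ge c/\theta$. Superadditivity over a bounded number of such intervals gives $\xi\le Cn$.

If $|\delta|>\theta^{1/y}$, then \eqref{h} gives
\[
\log\det\Omega(0,n)\ge|S_n-S_1|\ge c\,\theta^{1/y}(n-1)-D(n).
\]
In case (II) this implies $\xi\le C\theta^{-1/y}\log(1/\theta)$. In case (III) it implies $\xi\le C\theta^{-1/(y(1-\varpi))}\log(1/\theta)$, and $y$ may be taken as large as we like. This proves \eqref{xiz}.

Let $1<s<1+z'$ and $k:=\lfloor s\rfloor$. By \eqref{deriv} and \eqref{xiz}, the derivatives of $\gamma$ of orders $1,\dots,k$ have integrable majorants. Interpolating between the bounds of orders $k$ and $k+1$ gives
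\[
|\partial_\beta^k\gamma(\beta,\theta)-\partial_\beta^k\gamma(\beta',\theta)|\le C|\beta-\beta'|^{s-k}\theta^{-(s-1)/z'}.
\]
This is integrable at $\theta=0$. With Corollary~\ref{large} we conclude that $F\in C^s$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{two}]
The vector $(w(a),w(b))^\top$ is nonzero and is annihilated by the vector of letter frequencies, a left Perron vector of the incidence matrix. So it is an eigenvector for $\lambda_2$, and $u_k=\lambda_2^ku_0$ for the power of $\varsigma$ in use. Return words have the form $ab^i$, and $w(ab^i)=0$ holds for at most one $i$. If $u_0=0$, there would be a single return word and the subshift would be periodic. Now apply Lemma~\ref{growth} and Theorem~\ref{tri}.
\end{proof}

\subsection{The exponent in the marginal case}

Let $\varsigma$ be a primitive substitution on $\{a,b\}$ with $|\lambda_2|=1$. Passing to a power, we assume that $\lambda_2=1$ and that the incidence matrix is positive, with Perron eigenvalue $\lambda$. Then $w(\varsigma(x))=w(x)$ for both letters $x$. Let $\lambda_\pm$ be the Perron eigenvalues of $N_\varsigma(\pm w)$. The recursion \eqref{Y}, written for letters instead of return words, gives $Y_k^\pm\asymp\lambda_\pm^k$. Hence
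\begin{equation}\label{z}
z=\frac{\log\Lambda}{\log\lambda},\qquad\Lambda:=\sqrt{\lambda_+\lambda_-}\ge\lambda.
\end{equation}

\begin{theorem}\label{sharp}
Let $\varsigma$ be a primitive substitution on $\{a,b\}$ with $|\lambda_2|=1$ whose subshift is not periodic. Fix $J$ and $E_a$. Then $z$ is a real-analytic function of $E_b\in(0,\infty)$, and $z>1$ for $E_b\ne E_a$. Moreover,
\[
\alpha=1-z
\]
for all $E_b$ outside a set which has finitely many points in each compact subinterval of $(0,\infty)$.
\end{theorem}

\begin{example}
The square of the period-doubling substitution is $a\mapsto abaa$, $b\mapsto abab$. Here $w(a)=u$ and $w(b)=-2u$, where $u=\frac23\log\varrho$ with $\varrho$ from \eqref{rho}. The matrix
\[
N_\varsigma(w)=\begin{pmatrix}2+e^{-u}&e^u\\1+e^{-u}&1+e^u\end{pmatrix}
\]
has eigenvalues $1$ and $2+2\cosh u$. So \eqref{z} gives $z=\log_2(\varrho^{1/3}+\varrho^{-1/3})$, the value found in \cite{ITKS,HGB}. Outside a discrete set of couplings, the free energy is $C^s$ near $\beta_c$ for every $s<1+z$ and for no $s>1+z$.
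\end{example}

To prove the theorem we must exclude cancellation between different values of $\theta$. We do so by analytic continuation in $E_b$, starting from Onsager's model. The continuation is possible because the block renormalisation, which we take from \cite{HGB}, can be controlled for complex parameters.

For a pair $P=(P(a),P(b))$ of real $2\times2$ matrices, let $\Gamma(P)$ be the top Lyapunov exponent of the products along the subshift. Let $\mathcal O\subset\R^8$ be the open set of pairs with the following property: for some $n$ and some proper closed convex cone, all products along legal words of length $n$ map the nonzero vectors of the cone into its interior. By a theorem of Ruelle \cite[Theorem~3.1]{Ru}, applied to the $n$-th iterate, $\Gamma$ is real-analytic on $\mathcal O$.

The set $\mathcal O$ contains all pairs with positive entries. It also contains the pairs $\diag(1,e^{d(x)})$ for which $d$ has positive mean. Indeed, by unique ergodicity the sums of $d$ along long legal words are positive, and one can use the cone $\{|y_1|\le y_2\}$.

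\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $I\subset(0,\infty)$ be a compact interval containing $E_a$ in its interior. By the implicit function theorem and the simplicity of Perron eigenvalues, $\beta_c$, $w$, $\lambda_\pm$ and $\Lambda$ are holomorphic in $E_b$ on a connected complex neighbourhood $\mathcal U$ of $I$. In particular $z$ is real-analytic. Corollary~\ref{two} and Theorem~\ref{tri} give $z>1$ and $\alpha\le1-z$ for $E_b\ne E_a$. Shrinking $\mathcal U$, we may assume that on $\mathcal U$
\[
|\Lambda|\ge\lambda^{3/4},\qquad\|N_\varsigma(\pm w)^k\|\le C|\lambda_\pm|^k.
\]
In the rest of the proof constants may depend on $I$.

\medskip\noindent\textit{Renormalisation.}
Let $G:=\diag(1,\sqrt{\lambda_+/\lambda_-})$, and define a polynomial map on pairs of complex matrices by
\[
(\mathcal TP)(x):=G\,P(x_l)\cdots P(x_1)\,G^{-1},\qquad\text{where }\varsigma(x)=x_1\cdots x_l.
\]
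It fixes the pair $P^*(x)=\diag(1,e^{w(x)})$. Write $P-P^*=X^d+X^o$ with diagonal part $X^d$ and off-diagonal part $X^o$. The map commutes with conjugation by $\diag(1,-1)$. So for $|X^d|,|X^o|\le1$ it takes the form
\begin{align*}
X^d&\mapsto L_dX^d+O(|X^d|^2+|X^o|^2),\\
X^o&\mapsto L_oX^o+O(|X^d||X^o|+|X^o|^3).
\end{align*}
After dividing the second row of $P(x)-P^*(x)$ by $e^{w(x)}$, the linear map $L_d$ acts on each diagonal entry by the incidence matrix. The map $L_o$ acts on the upper and lower off-diagonal entries by $(\Lambda/\lambda_+)N_\varsigma(w)$ and $(\Lambda/\lambda_-)N_\varsigma(-w)$, respectively. Thus $\|L_d^k\|\le C\lambda^k$ and $\|L_o^k\|\le C|\Lambda|^k$.

Let $P^{(0)}$ be the pair of transfer matrices $M$ belonging to the two letters, at
\begin{equation}\label{scal}
\beta=\beta_c+t\lambda^{-k},\qquad\theta=y\Lambda^{-k},
\end{equation}
where $y,t$ are complex with $|y|,|t|\le\eta$. Let $X_j:=\mathcal T^jP^{(0)}-P^*$. We claim that for a large $C_1$ and a small $\eta$,
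\[
|X_j^d|\le C_1\eta\lambda^{j-k},\qquad|X_j^o|\le C_1\eta|\Lambda|^{j-k},\qquad0\le j\le k.
\]
For $j=0$ this holds with a constant $C$, since $X_0^d=O(|\delta|+|\theta|^2)$ and $X_0^o=O(|\theta|)$. If it holds for all $i<j$ and $C_1\eta\le1$, variation of constants gives
\begin{align*}
|X_j^d|&\le C\eta\lambda^{j-k}+C(C_1\eta)^2\sum_{i<j}\lambda^{j-i}\lambda^{\frac32(i-k)}\le C(1+C_1^2\eta)\,\eta\lambda^{j-k},\\
|X_j^o|&\le C\eta|\Lambda|^{j-k}+C(C_1\eta)^2\sum_{i<j}|\Lambda|^{j-k}\lambda^{i-k}\le C(1+C_1^2\eta)\,\eta|\Lambda|^{j-k}.
\end{align*}
The choice $C_1=2C$, $\eta\le C_1^{-2}$ closes the induction. Hence the pairs $P_k(y,t,E_b):=\mathcal T^kP^{(0)}$ are holomorphic and bounded uniformly in $k$, for $|y|,|t|<\eta$ and $E_b\in\mathcal U$.

\medskip\noindent\textit{Continuation of the Lyapunov exponents.}
Choose an integer $m$ with $\lambda^{m-1}>2\sup_{\mathcal U}|\Lambda|$; then $m\ge3$. Put
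\[
\theta_*:=\frac\eta2,\qquad y_0:=\frac{\theta_*}{\max_I\Lambda},\qquad t_0:=\frac{\theta_*}{m+1},
\]
and let $Z:=\{(y,t)\in[0,\theta_*]^2:\ y\ge y_0\text{ or }t\ge t_0\}$.

Let $(y,t)\in Z$ and $E_b\in I$. The matrix $P_k(x)$ is the product of the transfer matrices along $\varsigma^k(x)$, conjugated by $G^k$. By \eqref{h}, the sums $S_j$ along this word differ from their critical values by $O(1)$. So \eqref{entries} and $Y_k^\pm\asymp\lambda_\pm^k$ show that the off-diagonal entries of $P_k(x)$ are at least $cy$, and the diagonal ones at least $c$. For $y=0$ we have $P_k(x)=\diag(1,e^{d(x)})$, where $d$ has mean at least $ct_0$, again by \eqref{h}.

By Cauchy's estimates the $P_k$ are uniformly Lipschitz near $Z\times I$. It follows that the closure of $\bigcup_kP_k(Z\times I)$ is a compact subset of $\mathcal O$. The function $\Gamma$ extends to a bounded holomorphic function near this set. Therefore the functions
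\[
\Gamma_k(y,t,E_b):=\Gamma(P_k(y,t,E_b))
\]
are holomorphic and uniformly bounded on a complex neighbourhood of $Z\times I$ which does not depend on $k$.

For real arguments with $y>0$ we have $\Gamma_k=\lambda^k\gamma(\beta,\theta)$, with $\beta,\theta$ from \eqref{scal}. To see this, note that for positive matrices the logarithm of the norm of a product is additive up to a bounded error. By unique ergodicity the exponent is therefore attained uniformly along legal words, and $|\varsigma^k(\x)|/|\x|\to\lambda^k$ as $|\x|\to\infty$.

\medskip\noindent\textit{Finite differences.}
Let $h:=t_0\lambda^{-n}$. For $E_b\in I$ and $\delta\in[h,(m+1)h]$ we split $(0,\theta_*)$ at the points $\theta_*\Lambda^{-k}$, $1\le k\le n$, and obtain
\begin{equation}\label{split}
\begin{split}
\int_0^{\theta_*}\gamma\dd\theta={}&\sum_{k=0}^{n-1}(\lambda\Lambda)^{-k}\int_{\theta_*/\Lambda}^{\theta_*}\Gamma_k(y,\lambda^k\delta,E_b)\dd y\\
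&+(\lambda\Lambda)^{-n}\int_0^{\theta_*}\Gamma_n(y,\lambda^n\delta,E_b)\dd y.
\end{split}
\end{equation}
All arguments lie in $Z\times I$. With integration along straight segments, the right side is holomorphic in $E_b$ on a smaller connected neighbourhood $\mathcal U'$ of $I$, independent of $n$.

Write $\Delta_h^mf:=\sum_{i=0}^m(-1)^{m-i}\binom mif((i+1)h)$ for functions $f$ of $\delta$. Let $B_n(E_b)$ be $(\lambda\Lambda)^n$ times $\Delta_h^m$ of the right side of \eqref{split}. By Cauchy's estimates in $t$, the $m$-th difference of the $k$-th integral is $O(\lambda^{m(k-n)})$. Our choice of $m$ gives
\[
|B_n|\le C\sum_{k=0}^n|\lambda\Lambda|^{n-k}\lambda^{m(k-n)}\le C\qquad\text{on }\mathcal U'.
\]
For $E_b\in I$, the rest of \eqref{F} is smooth by Corollary~\ref{large}, so its $m$-th difference is $O(h^m)$. Since $\lambda\Lambda=\lambda^{1+z}<\lambda^m$,
\begin{equation}\label{B}
B_n(E_b)=2\pi\lambda^{n(1+z)}\Delta_h^mF(\beta_c+\cdot)+o(1).
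\end{equation}

Suppose that $F\in C^s$ near $\beta_c$ for some $s>1+z$; we may take $s<m$. Then $\Delta_h^mF(\beta_c+\cdot)=O(h^s)$, and $B_n(E_b)\to0$ by \eqref{B}. If this happened for infinitely many $E_b\in I$, Vitali's theorem would give $B_n\to0$ on all of $\mathcal U'$.

However, at $E_b=E_a$ we have $z=1$, and Onsager's free energy has the form $F_1(\delta)+F_2(\delta)\log|\delta|$. Here $F_1,F_2$ are analytic and $F_2(\delta)=-\frac A2\delta^2+O(\delta^3)$ with $A>0$; see \cite{On} and \cite[Chapter~V]{MW2}. Thus
\[
h^{-2}\Delta_h^mF(\beta_c+\cdot)\to-\tfrac A2\,\Delta_1^m(\delta^2\log\delta).
\]
The limit is nonzero, since the $m$-th derivative of $\delta^2\log\delta$ has no zero on $(0,\infty)$. So $B_n(E_a)$ does not tend to zero. Hence $\alpha<1-z$ is possible for only finitely many $E_b\in I$.
\end{proof}

The proof does not locate the exceptional couplings, and it has no counterpart in case (III).

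\begin{question}
Is the exceptional set in Theorem~\ref{sharp} empty? Is the free energy non-analytic at $\beta_c$ in case {\rm(III)} of Theorem~\ref{tri}?
\end{question}

\end{document}
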